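\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\from}{\colon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}

\title[The Kadec--Pe{\l}czy\'nski problem for metric spaces]{The Kadec--Pe{\l}czy\'nski problem for metric spaces in the reflexive range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a compact metric space that has a bi-Lipschitz embedding into $\ell_p$ for every $p\in[1,\infty)$ other than $2$, but none into Hilbert space. The Kadec--Pe{\l}czy\'nski theorem therefore has no metric analogue for any pair of exponents $1\le p<2<q<\infty$. Naor and Young proved this for $p=1$. Our space is made of layers of thin bumps, resembling those that Chousionis, Li, and Young used for the Heisenberg Riesz transform, but it lives in a vector space over $\F$.

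It follows that for $1<p<2<q<\infty$ there are Lipschitz maps $\ell_q\to\ell_p$ that do not factor through any subset of Hilbert space. We also show that for any sequence of non-Hilbertian Banach spaces $X_i$, some metric space embeds into every $\ell_2(X_i)$ and not into Hilbert space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{distortion} $c_X(M)$ of a metric space $(M,d)$ in a Banach space $X$ is the infimum of the numbers $D\ge 1$ for which some map $F\from M\to X$ satisfies
$$d(x,x')\le \|F(x)-F(x')\|\le D\,d(x,x')\qquad\text{for all }x,x'\in M.$$
We say that $M$ \emph{embeds} into $X$ if $c_X(M)<\infty$, and we write $c_p$ for $c_{L_p}$. Every $L_p$ contains an isometric copy of $\ell_2$. A classical theorem of Kadec and Pe{\l}czy\'nski \cite{KP} gives a converse: if $1\le p<2<q<\infty$, a Banach space that is isomorphic both to a subspace of $L_p$ and to a subspace of $L_q$ is isomorphic to a Hilbert space. Kwapie\'n \cite{Kw} explained this by showing that type $2$ and cotype $2$ together characterize Hilbert spaces. By his work and that of Maurey \cite{Mau}, every bounded operator from a subspace of $L_q$ to $L_p$ factors through a Hilbert space and extends to all of $L_q$.

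The Ribe program asks which results of this kind survive when Banach spaces are replaced by metric spaces and operators by Lipschitz maps; see \cite{Naor}. Johnson and Lindenstrauss \cite{JL} asked for a Lipschitz version of Maurey's theorem. For $p>1$, the extension half does survive, by work of Ball \cite{Ball} and of Naor, Peres, Schramm, and Sheffield \cite{NPSS}. There is also positive evidence for the Kadec--Pe{\l}czy\'nski theorem. By results of Bourgain \cite{Bou} and of Lee, Naor, and Peres \cite{LNP}, a weighted tree that embeds into $L_p$ for some $1<p<\infty$ embeds into Hilbert space.

Whether \emph{every} metric space that embeds into $L_p$ and $L_q$ embeds into Hilbert space was a long-standing question. Naor and Young \cite{NY} answered it negatively when $p=1$. For $2<q\le4$, they found metrics on the Heisenberg group that embed into $\ell_1$ and into $\ell_r$ for all $r\ge q$, but into no $L_r$ with $1<r<q$. They also obtained Lipschitz maps $\ell_q\to\ell_1$ that do not factor through a subset of Hilbert space.

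The exponent $1$ is essential to those examples. Their obstruction is an inequality of Lafforgue and Naor \cite{LN1} that comes from uniform convexity, and for $1<p<2$ the space $L_p$ is uniformly convex of the same power type as Hilbert space. The usual obstructions from trees, diamond graphs, and Laakso graphs also apply to $L_p$. To the best of our knowledge, both the embedding problem and the factorization problem have remained open for every pair $1<p<2<q<\infty$. We settle both, and one space works for all exponents.

\begin{thm}\label{thm:main}
There is a compact metric space that embeds into $\ell_p$ for every $p\in[1,\infty)\setminus\{2\}$ and does not embed into Hilbert space. It also embeds into every Banach space that fails to have type $p$ for some $p<2$ or fails to have cotype $q$ for some $q>2$.
\end{thm}

This space has every bi-Lipschitz invariant property that passes to subsets and holds for at least one $\ell_p$ with $p\neq2$. In particular, Markov type $2$ \cite{NPSS}, Markov $2$--convexity \cite{LNP}, and metric cotype $2$ \cite{MN} do not together imply that a space embeds into Hilbert space.

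The gap in the set of exponents can be widened at will, including beyond the exponent $4$ that bounds the examples of \cite{NY}.

\begin{thm}\label{thm:range}
Let $2<q<\infty$ and let $I$ be either $[1,2)\cup[q,\infty)$ or $[1,2)\cup(q,\infty)$. There is a compact metric space that embeds into $\ell_p$ for every $p\in I$ and does not embed into $L_p$ for any $p\in[1,\infty)\setminus I$.
\end{thm}

\begin{cor}\label{cor:factor}
Let $1<p<2<q<\infty$. There is a Lipschitz map $f\from\ell_q\to\ell_p$ such that for no $r\in[2,q)$ can one write $f=h\circ g$ with $g\from\ell_q\to L_r$ and $h\from g(\ell_q)\to\ell_p$ Lipschitz. In particular, $f$ does not factor through a subset of Hilbert space.
\end{cor}

Passing from $X$ to $\ell_2(X)$ preserves type $2$ and cotype $2$. Up to this operation, the next theorem shows that the metric form of Kwapie\'n's theorem fails for every choice of non-Hilbertian spaces, however close to Hilbert space they are.

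\begin{thm}\label{thm:general}
Let $X_1,X_2,\dots$ be Banach spaces, none of them isomorphic to a Hilbert space. There is a compact metric space that embeds into $\ell_2(X_i)$ for every $i$ and does not embed into Hilbert space.
\end{thm}

Our construction resembles the scheme by which Chousionis, Li, and Young \cite{CLY}, building on \cite{NY}, showed that the Heisenberg Riesz transform can be unbounded on an intrinsic Lipschitz graph. They perturb a plane by $N$ layers of bumps of aspect ratio $A$ at geometrically decreasing scales, laying each layer along the curves that the earlier layers produced. A layer uses up a fraction of about $A^{-4}$ of the room allowed by the Lipschitz condition, and it changes the Riesz transform by about $A^{-1}$. These changes are nearly orthogonal, so $N\approx A^4$ layers produce a total of order $\sqrt N/A\approx A$.

We arrange the same imbalance between embeddings into $L_q$ and embeddings into $L_2$. Our spaces $M_N=M_N(\bA)$ are finite, and they depend on:
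\begin{enumerate}
\item the number $N$ of layers, and
\item a sequence $\bA=(A_k)_{k\ge0}$ of aspect ratios in $[1,\infty]$.
\end{enumerate}
We call $\bA$ \emph{admissible} if $A_0=1$ and its finite terms are nondecreasing. Setting $A_k=\infty$ switches off the $k$th layer, which lets us separate the scales of the remaining ones.

\begin{prop}\label{prop:main}
For every admissible $\bA$ and every $N\ge1$,
\begin{align}
c_p(M_N)&\lesssim (2-p)^{-1/p} &&\text{if }1\le p<2,\label{eq:main-p}\\
c_q(M_N)&\approx_q\Big(\sum_{k=0}^N A_k^{-q}\Big)^{1/q} &&\text{if }2\le q<\infty.\label{eq:main-q}
\end{align}
\end{prop}

For instance, $A^4$ layers of aspect ratio $A$ give $c_4\approx1$ and $c_2\approx A$, just as in \cite{CLY}. The main point is that \eqref{eq:main-p} holds at the same time. Bumps placed along geodesics cannot achieve this, since uniform convexity charges about $A^{-2}$ for each layer in $L_p$ as well.

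We get around this by splitting an edge of length $r$ into two edges of length $r/\sqrt2$ instead of $r/2$. Write $r_k=2^{-k/2}$. The $k$th layer is detected by a random two-valued function of amplitude $r_k/A_k$, which jumps across an edge of length $r_l<r_k$ with probability at most $(r_l/r_k)^2$. As a map into $L_p$, it stretches that edge by a factor of at most
$$A_k^{-1}(r_l/r_k)^{2/p-1}.$$
When $p=2$ this bound does not decay, and the layers accumulate. When $p<2$ it decays geometrically in $l-k$.

Two difficulties remain. First, the shorter edges could make the layers cheap in Hilbert space too. To prevent this, we work in a vector space over $\F$ spanned by the edges, where Enflo's inequality for cubes \cite{Enflo} takes the place of the triangle inequality along geodesics. Second, we must control all pairs of points in that vector space, and not only the edges. We do so by showing that for each pair, each layer is either saturated or dominated by a single Hilbertian metric. No stopping time is needed.

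Several other known ideas enter. The recursion is that of the diamond and Laakso graphs \cite{NR,Laakso}, and thin versions of these graphs and of the Heisenberg group were embedded into $L_q$ in \cite{BGN,LN2}. Our random functions are related to the random cuts of series-parallel graphs in \cite{GNRS}. Quotients of cubes were used for nonembeddability in \cite{KN}, and recursive constructions involving cubes in \cite{LM}. The summation over scales behind \eqref{eq:main-p} is as in Assouad's theorem \cite{Ass}, and martingale proofs of Enflo-type inequalities are standard; see \cite{NS}.

We leave two questions open. The square of our metric is again a metric, so by \cite{Ass} the space in Theorem~\ref{thm:main} cannot be doubling.

\begin{question}
Let $1<p<2<q<\infty$. Does every doubling metric space that embeds into $L_p$ and $L_q$ embed into Hilbert space?
\end{question}

Theorem~\ref{thm:range} shows that embeddings into $L_p$ and $L_q$ do not yield one into $L_r$ when $p<2\le r<q$. It does not address the other positions of $r$.

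\begin{question}
Let $1<p<r<2<q$ or $2<p<r<q$. Does every metric space that embeds into $L_p$ and $L_q$ embed into $L_r$?
\end{question}

\subsection{Roadmap}
Section~\ref{sec:prelim} lists the results that we quote and reduces our theorems to statements about finite spaces. In Section~\ref{sec:construction} we define $M_N$ and prove the dichotomy between saturated and dominated layers, on which all of our embeddings rest. The upper bounds of Proposition~\ref{prop:main} are proved in Section~\ref{sec:upper} and the lower bound in Section~\ref{sec:orth}. Section~\ref{sec:other} adapts the two embeddings to general Banach spaces, and Section~\ref{sec:proofs} assembles the theorems.

\section{Preliminaries}\label{sec:prelim}

We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$, and $a\approx b$ if also $b\lesssim a$. A subscript names a parameter on which $C$ may depend. All Banach spaces are real.

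\subsection{Type, cotype, and extensions}
The symbols $\varepsilon_i$ and $\gamma_i$ denote independent uniform signs and independent standard Gaussians. A Banach space $X$ has \emph{type $p$}, respectively \emph{cotype $q$}, if there is a $C$ such that all finite sequences in $X$ satisfy
$$\Big(\E\Big\|\sum\varepsilon_ix_i\Big\|^2\Big)^{\frac12}\le C\Big(\sum\|x_i\|^p\Big)^{\frac1p},\quad\text{resp.}\quad
\Big(\sum\|x_i\|^q\Big)^{\frac1q}\le C\Big(\E\Big\|\sum\varepsilon_ix_i\Big\|^2\Big)^{\frac12}.$$
Replacing $\varepsilon_i$ by $\gamma_i$ defines \emph{Gaussian cotype $q$}. The \emph{contraction principle} says that $\E\|\sum a_i\varepsilon_ix_i\|^2$ and $\E\|\sum a_i\gamma_ix_i\|^2$ are nondecreasing functions of each $|a_i|$.

\begin{thm}[\cite{Kw}]\label{thm:Kw}
A Banach space with type $2$ and Gaussian cotype $2$ is isomorphic to a Hilbert space.
\end{thm}

\begin{thm}[\cite{MP}]\label{thm:MP}
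Let $X$ be infinite-dimensional, let $p_X\le2$ be the supremum of its types, and let $q_X\ge2$ be the infimum of its cotypes. For every $n$, the spaces $\ell_{p_X}^n$ and $\ell_{q_X}^n$ are $2$--isomorphic to subspaces of $X$. If $q_X=\infty$, then $p_X=1$.
\end{thm}

\begin{thm}[\cite{Ball,NPSS}]\label{thm:ext}
Let $1<p\le2\le q<\infty$. Every Lipschitz map from a subset of $\ell_q$ to $\ell_p$ extends to a Lipschitz map $\ell_q\to\ell_p$.
\end{thm}

Approximation by simple functions shows that a finite subset of $L_p(\mu)$ embeds into some $\ell_p^n$ with distortion at most $2$, for any measure $\mu$. Likewise, a finite subset of $L_2(\mu;X)$ embeds into $\ell_2(X)$ with distortion at most $2$.

\subsection{Martingales}
Let $2\le q<\infty$ and let $g_0,\dots,g_m$ be a real martingale with differences $d_j=g_j-g_{j-1}$. Burkholder's inequality \cite{Bur} states that $\|g_m-g_0\|_q\approx_q\|(\sum d_j^2)^{1/2}\|_q$. By the triangle inequality in $L_{q/2}$, it gives
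\begin{equation}\label{eq:mtype}
\|g_m-g_0\|_q^2\lesssim_q\sum_j\|d_j\|_q^2.
\end{equation}
Since $\sum|d_j|^q\le(\sum d_j^2)^{q/2}$ and $\|g_0\|_q\le\|g_m\|_q$, it also gives
\begin{equation}\label{eq:mcotype}
\sum_j\|d_j\|_q^q\lesssim_q\|g_m\|_q^q.
\end{equation}

\subsection{Gluing finite spaces}
We give $\R\oplus X$ the norm $|t|+\|x\|$.

\begin{lemma}\label{lem:glue}
Let $Y_1,Y_2,\dots$ be finite metric spaces of diameter at most $1$. There is a compact metric space $M$ such that for every Banach space $X$,
$$\sup_jc_X(Y_j)\le c_X(M)\qquad\text{and}\qquad c_{\R\oplus X}(M)\lesssim\sup_jc_X(Y_j).$$
\end{lemma}

\begin{proof}
Let $M$ be the disjoint union of the $Y_j$ and one more point $o$. Let $t=2^{-j}$ on $Y_j$ and $t(o)=0$. Set $d(x,x')=2^{-j}d_{Y_j}(x,x')$ if $x,x'\in Y_j$, and $d(x,x')=|t(x)-t(x')|$ otherwise. The piece $Y_j$ has diameter at most $2^{-j}$ and lies at distance at least $2^{-j-1}$ from the rest of $M$, so $d$ is a metric. The pieces converge to $o$, so $M$ is compact. The first inequality is clear.

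For the second, let $F_j\from Y_j\to X$ be noncontracting and $D$--Lipschitz. After a translation, $\|F_j\|\le D$ on $Y_j$. Define $F(x)=(2^{-j},2^{-j}F_j(x))$ on $Y_j$ and $F(o)=0$. If $t(x)\ne t(x')$, then $t(x)+t(x')\le3|t(x)-t(x')|$, so
$$d(x,x')\le\|F(x)-F(x')\|\le(1+3D)\,d(x,x').$$
The same bounds hold within each piece.
\end{proof}

\section{Construction}\label{sec:construction}

In this section we define a vector space $V$ over $\F$ and a sequence of random linear functionals on it, one for each layer. The metric will record how often these functionals separate two points.

\subsection{Layers of bumps}
Let $W_k$ be the set of words of length $k$ in the four letters $(a,b)\in\{0,1\}^2$, and let $W=\bigcup_{k\ge0}W_k$. We write $\ell(w)$ for the length of $w$ and $w|k$ for its prefix of length $k$.

Let $V$ be the vector space over $\F$ with basis $\{y_k:k\ge0\}\cup\{e_w:w\in W\}$, and let
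$$V_k=\operatorname{span}\big(\{y_j:j\le k\}\cup\{e_w:\ell(w)<k\}\big).$$
We define the \emph{edges} $s_w\in V_{\ell(w)}$ by $s_\emptyset=y_0$ and
$$s_{w(a,b)}=e_w+as_w+by_k,\qquad w\in W_{k-1}.$$
For $w\in W_{k-1}$ and $a,b\in\{0,1\}$, they satisfy
\begin{align}
s_{w(0,b)}+s_{w(1,b)}&=s_w,\label{eq:series}\\
s_{w(a,0)}+s_{w(a,1)}&=y_k.\label{eq:parallel}
\end{align}
Thus the $k$th layer joins $x$ to $x+s_w$ by two paths of two edges each, with midpoints $x+e_w$ and $x+e_w+y_k$. We think of this quadrilateral as a bump. All the bumps of the $k$th layer open in the same direction $y_k$.

\subsection{Random retractions}
Let $(\xi_w)_{w\in W}$ be independent uniform elements of $\F$. For $k\ge1$, let $\pi_k\from V_k\to V_{k-1}$ be the random linear map that is the identity on $V_{k-1}$ and satisfies
$$\pi_k(y_k)=0,\qquad\pi_k(e_w)=\xi_ws_w\quad(w\in W_{k-1}).$$
Then $\pi_k(s_{w(a,b)})=(\xi_w+a)s_w$. Let $\Pi_k\from V\to V_k$ be the retraction that equals $\pi_{k+1}\circ\dots\circ\pi_N$ on $V_N$ for each $N>k$. If $w=(a_1,b_1)\cdots(a_l,b_l)$ and $k\le l$, then
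\begin{equation}\label{eq:proj-edge}
\Pi_k(s_w)=\Big(\prod_{j=k}^{l-1}(\xi_{w|j}+a_{j+1})\Big)s_{w|k},
\end{equation}
and the coefficient equals $1$ with probability $2^{k-l}$.

Let $\lambda_k\from V\to\F$ be the coefficient of $y_k$. For $k\ge0$ and $z\in V$, define
$$\phi_k=\lambda_k\circ\Pi_k,\qquad h_k(z)=\Prob(\phi_k(z)=1).$$
Each $h_k$ is subadditive, and $h_k$ vanishes on $V_N$ if $k>N$. Also $h_j(y_k)$ is $1$ if $j=k$ and $0$ otherwise. By \eqref{eq:proj-edge},
\begin{equation}\label{eq:h-edge}
h_0(s_w)=2^{-l}\quad\text{and}\quad h_k(s_w)\le2^{k-l}\qquad\text{for }w\in W_l,\ k\ge0.
\end{equation}

\subsection{The metric}
Fix an admissible sequence $\bA$ and let $r_k=2^{-k/2}$. With the convention $\infty^{-1}=0$, define
\begin{equation}\label{eq:metric}
\|z\|_\bA=\max_{k\ge0}A_k^{-1}r_k\,h_k(z)^{1/2}.
\end{equation}
Then $d(x,x')=\|x+x'\|_\bA$ is a translation-invariant pseudometric on $V$ of diameter at most $1$. Let $M_N=M_N(\bA)$ be the finite metric space obtained from $V_N$ by identifying points at distance zero. We regard maps on $M_N$ as maps on $V_N$. The computations above give
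\begin{equation}\label{eq:lengths}
\|s_w\|_\bA=r_{\ell(w)},\qquad\|y_k\|_\bA=A_k^{-1}r_k.
\end{equation}
A bump of the $k$th layer therefore has sides of length $r_k$ and width $r_k/A_k$.

We say that a layer $k\ge1$ is \emph{saturated} at $z$ if $h_k(z)\ge\frac12$, and we let $S(z)$ be the set of these layers. The next proposition is the main property of the construction.

\begin{prop}\label{prop:dichotomy}
Let $z\in V$. Then
\begin{equation}\label{eq:dominated}
r_k^2\,h_k(z)\le h_0(z)\qquad\text{for every }k\notin S(z),
\end{equation}
and
\begin{equation}\label{eq:saturated}
\sum_{k\in S(z)}A_k^{-1}r_k\le5\|z\|_\bA.
\end{equation}
In particular, the maximum in \eqref{eq:metric} is attained at $k=0$ or at some $k\in S(z)$.
\end{prop}

For the proof, we describe the law of $\Pi_k(z)$.

\begin{lemma}\label{lem:law}
Let $z\in V$ and $k\ge1$. There are a nonrandom $z'\in V_k$ and random elements $\beta_w\in\F$, $w\in W_k$, such that
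$$\Pi_k(z)=z'+\sum_{w\in W_k}\beta_ws_w.$$
The $\beta_w$ are independent of one another and of $(\xi_u)_{\ell(u)<k}$, and $\Prob(\beta_w=1)\le\frac12$.
\end{lemma}

\begin{proof}
Expand $z$ in the basis of $V$. The map $\Pi_k$ fixes the basis vectors in $V_k$ and kills $y_j$ for $j>k$. If $\ell(u)\ge k$, then $\Pi_k(e_u)=\xi_u\Pi_k(s_u)$. By \eqref{eq:proj-edge}, this is a multiple of $s_{u|k}$, and the coefficient depends only on variables $\xi_v$ such that $v$ begins with $u|k$.

Collecting terms gives the formula, with $\beta_w$ a function of the $\xi_v$ for which $v$ begins with $w$. These sets of variables are disjoint from one another and from $(\xi_u)_{\ell(u)<k}$. Finally, whenever $\Prob(\beta_w=1)>\frac12$, we replace $\beta_w$ by $\beta_w+1$ and $z'$ by $z'+s_w$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dichotomy}]
Inequality \eqref{eq:dominated} is trivial for $k=0$, so let $k\ge1$ with $h_k(z)<\frac12$. With the notation of Lemma~\ref{lem:law}, let
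$$m_w=\E(-1)^{\beta_w}\in[0,1],\qquad m=\prod_{w\in W_k}m_w.$$
Every fixed linear functional $\theta\from V_k\to\F$ satisfies
\begin{equation}\label{eq:bias}
\E(-1)^{\theta(\Pi_k(z))}=(-1)^{\theta(z')}\prod_{w:\,\theta(s_w)=1}m_w.
\end{equation}

First take $\theta=\lambda_k$. The left side of \eqref{eq:bias} is $1-2h_k(z)$, which is positive. The sign on the right is therefore $+1$, and
\begin{equation}\label{eq:hk-upper}
2h_k(z)\le1-m.
\end{equation}

Next, $\phi_0=\phi_0\circ\Pi_k$, and the restriction of $\phi_0$ to $V_k$ depends only on $(\xi_u)_{\ell(u)<k}$. We condition on these variables and take $\theta=\phi_0|_{V_k}$ in \eqref{eq:bias}. Writing $J=\{w\in W_k:\phi_0(s_w)=1\}$, we get
$$2h_0(z)\ge\E\Big[1-\prod_{w\in J}m_w\Big].$$
Fix a total order on $W_k$. By telescoping,
$$1-\prod_{w\in J}m_w=\sum_{w\in J}(1-m_w)\prod_{u\in J,\,u<w}m_u\ge\sum_{w\in J}(1-m_w)\prod_{u\in W_k,\,u<w}m_u.$$
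Each $w$ belongs to $J$ with probability $2^{-k}$ by \eqref{eq:h-edge}. Taking expectations and telescoping again gives $2h_0(z)\ge2^{-k}(1-m)$. Together with \eqref{eq:hk-upper}, this proves \eqref{eq:dominated}.

For \eqref{eq:saturated}, let $j$ be the least element of $S(z)$ with $A_j<\infty$; if there is none, the sum is zero. Then $\|z\|_\bA\ge A_j^{-1}r_j/\sqrt2$. Since $\bA$ is admissible,
$$\sum_{k\in S(z)}A_k^{-1}r_k\le\frac{A_j^{-1}r_j}{1-2^{-1/2}}\le\frac{\sqrt2}{1-2^{-1/2}}\|z\|_\bA\le5\|z\|_\bA.$$
The last assertion follows from \eqref{eq:dominated}, because $A_k\ge1=A_0$.
\end{proof}

\section{Upper bounds on the distortion}\label{sec:upper}

Here we prove \eqref{eq:main-p} and the upper bound in \eqref{eq:main-q}. In this section and in Section~\ref{sec:other}, we fix $x,x'\in V_N$ and write
$$z=x+x',\qquad h_k=h_k(z),\qquad S=S(z),\qquad\Delta F=F(x)-F(x').$$

We use two representations of each layer. Let $u_k(x)$ be the indicator of the event $\{\phi_k(x)=1\}$. Then
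\begin{equation}\label{eq:uk}
\|\Delta u_k\|_p=h_k^{1/p}\qquad\text{for }1\le p<\infty.
\end{equation}
We can also compose $u_k\from V_N\to L_2$ with a linear isometry of $L_2$ onto a space of centered Gaussian variables. This produces independent Gaussian processes $G_0,\dots,G_N$ on $V_N$ with $\E|\Delta G_k|^2=h_k$. For a given $p$, the map $g_k=G_k/\|\gamma_1\|_p$ satisfies
\begin{equation}\label{eq:gk}
\|\Delta g_k\|_p=h_k^{1/2}.
\end{equation}
An $\ell_p$--sum of $L_p$ spaces is again an $L_p$ space, so we may combine these maps in direct sums.

\begin{lemma}\label{lem:upper-q}
If $2\le q<\infty$, then $c_q(M_N)\le6\big(\sum_{k=0}^NA_k^{-q}\big)^{1/q}$.
\end{lemma}

\begin{proof}
Let $F=\bigoplus_{k=0}^NA_k^{-1}r_kg_k$, so that
$$\|\Delta F\|_q^q=\sum_{k=0}^N\big(A_k^{-1}r_kh_k^{1/2}\big)^q\ge\|z\|_\bA^q.$$
By \eqref{eq:dominated}, a term with $k\notin S$ is at most $A_k^{-q}h_0^{q/2}\le A_k^{-q}\|z\|_\bA^q$. By \eqref{eq:saturated}, the terms with $k\in S$ add up to at most $(5\|z\|_\bA)^q$. The lemma follows because $A_0=1$.
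\end{proof}

\begin{lemma}\label{lem:upper-p}
If $1\le p<2$, then $c_p(M_N)\lesssim(2-p)^{-1/p}$.
\end{lemma}

\begin{proof}
We now use the Gaussian representation only for $k=0$. Let
$$F=g_0\oplus\bigoplus_{k=1}^NA_k^{-1}r_ku_k,\qquad\text{so that}\qquad\|\Delta F\|_p^p=h_0^{p/2}+\sum_{k=1}^NA_k^{-p}r_k^p\,h_k.$$
If $k\in S$, then $h_k^{1/p}\ge h_k\ge h_k^{1/2}/\sqrt2$. The last assertion of Proposition~\ref{prop:dichotomy} therefore gives $\|\Delta F\|_p\ge\|z\|_\bA/\sqrt2$.

For the upper bound, the terms with $k\in S$ add up to at most $(5\|z\|_\bA)^p$ by \eqref{eq:saturated}. For $k\notin S$, we have $h_k\le\min\{1,2^kh_0\}$ by \eqref{eq:dominated}. These terms vanish if $h_0=0$. Otherwise, write $h_0=2^{-t}$ with $t\ge0$. Then
\begin{align*}
\sum_{k\ge1}r_k^p\min\{1,2^kh_0\}
&=h_0^{p/2}\Big(\sum_{1\le k<t}2^{-(t-k)(1-p/2)}+\sum_{k\ge\max\{1,t\}}2^{-(k-t)p/2}\Big)\\
&\lesssim\frac{h_0^{p/2}}{2-p}.
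\end{align*}
Since $h_0^{1/2}\le\|z\|_\bA$, we conclude that $\|\Delta F\|_p^p\lesssim(2-p)^{-1}\|z\|_\bA^p$.
\end{proof}

\section{Orthogonality of the layers}\label{sec:orth}

In this section we fix $2\le q<\infty$ and prove the lower bound in \eqref{eq:main-q}. Norms of functions on $V_N$ are taken with respect to the uniform probability measure. For $f\from V_N\to\R$ and $v\in V_N$, let
$$D_vf(x)=\frac{f(x)-f(x+v)}2,\qquad E_vf(x)=\frac{f(x)+f(x+v)}2.$$
These operators are commuting projections of norm at most $1$ on $L_q(V_N)$, and $D_v+E_v=\mathrm{id}$. The product $E_{v_1}\cdots E_{v_j}$ is the conditional expectation that averages over the cosets of $\operatorname{span}\{v_1,\dots,v_j\}$. We measure the variation of $f$ along the shortest edges by
$$\cE(f)=\Big(4^{-N}\sum_{w\in W_N}\big\|r_N^{-1}D_{s_w}f\big\|_q^q\Big)^{1/q}.$$

\begin{prop}\label{prop:poincare}
Every $f\from V_N\to\R$ satisfies
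$$\sum_{k=1}^N\big\|r_k^{-1}D_{y_k}f\big\|_q^q\lesssim_q\cE(f)^q.$$
\end{prop}

This proposition completes the proof of Proposition~\ref{prop:main}.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
The upper bounds are Lemmas~\ref{lem:upper-q} and \ref{lem:upper-p}. Let $F\from M_N\to L_q(\Omega)$ be noncontracting and $D$--Lipschitz. Apply Proposition~\ref{prop:poincare} to $x\mapsto F(x)(\omega)$ and integrate over $\omega\in\Omega$. By \eqref{eq:lengths},
$$\|F(x)-F(x+y_k)\|_q\ge A_k^{-1}r_k\qquad\text{and}\qquad\|F(x)-F(x+s_w)\|_q\le Dr_N$$
for all $x\in V_N$, $1\le k\le N$, and $w\in W_N$. Hence $\sum_{k=1}^NA_k^{-q}\lesssim_qD^q$. Since $D\ge1$, we may include the term $k=0$.
\end{proof}

To prove Proposition~\ref{prop:poincare}, we first bound a single layer. This is the step that fails for exponents below $2$.

\begin{lemma}\label{lem:one-layer}
For $1\le k\le N$ and $f\from V_N\to\R$, we have $\|r_k^{-1}D_{y_k}f\|_q\lesssim_q\cE(f)$.
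\end{lemma}

\begin{proof}
Partition the words $(a_1,b_1)\cdots(a_N,b_N)$ of $W_N$ into classes by fixing the first $k-1$ letters, the bit $a_k$, and the bits $b_{k+1},\dots,b_N$. The bits $b_k,a_{k+1},\dots,a_N$ are free, so each class $C$ has $n=2^{N-k+1}$ elements. Sum $s_w$ over $a_N,\dots,a_{k+1}$ in turn using \eqref{eq:series}, and then over $b_k$ using \eqref{eq:parallel}. This gives
$$\sum_{w\in C}s_w=y_k.$$

List the vectors $s_w$, $w\in C$, as $v_1,\dots,v_n$, and let $g=D_{y_k}f$. Since $y_k$ lies in the span of the $v_j$ and $E_{y_k}g=0$, we have $E_{v_1}\cdots E_{v_n}g=0$. The sequence
$$E_{v_1}\cdots E_{v_n}g,\quad E_{v_1}\cdots E_{v_{n-1}}g,\quad\dots,\quad E_{v_1}g,\quad g$$
is thus a martingale that starts at $0$. Its differences are the functions $E_{v_1}\cdots E_{v_{j-1}}D_{v_j}g$, whose norms are at most $\|D_{v_j}f\|_q$. By \eqref{eq:mtype} and H\"older's inequality,
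$$\|g\|_q^q\lesssim_q\Big(\sum_{w\in C}\|D_{s_w}f\|_q^2\Big)^{q/2}\le n^{q/2}\cdot\frac1n\sum_{w\in C}\|D_{s_w}f\|_q^q.$$
Averaging over the classes gives $\|g\|_q\lesssim_q\sqrt n\,r_N\cE(f)=\sqrt2\,r_k\cE(f)$.
\end{proof}

We now show that different layers draw on different parts of $\cE(f)$.

\begin{proof}[Proof of Proposition~\ref{prop:poincare}]
For $1\le k\le N$, let $T_k=E_{y_k}\cdots E_{y_N}$, and let $T_{N+1}=\mathrm{id}$. Define
$$Q_k=T_{k+1}-T_k=D_{y_k}T_{k+1}.$$
For any $g$, the sequence $T_1g,\dots,T_{N+1}g=g$ is a martingale with differences $Q_kg$. We apply \eqref{eq:mcotype} to $g=D_{s_w}f$ and average over $w\in W_N$. Since $Q_k$ commutes with $D_{s_w}$, this gives
$$\sum_{k=1}^N\cE(Q_kf)^q\lesssim_q\cE(f)^q.$$
As $D_{y_k}Q_k=Q_k$, Lemma~\ref{lem:one-layer} applied to $Q_kf$ gives $\|r_k^{-1}Q_kf\|_q\lesssim_q\cE(Q_kf)$. Therefore
\begin{equation}\label{eq:Qk}
\sum_{k=1}^N\big\|r_k^{-1}Q_kf\big\|_q^q\lesssim_q\cE(f)^q.
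\end{equation}

Finally, $\mathrm{id}=T_k+\sum_{j=k}^NQ_j$ and $D_{y_k}T_k=0$, so
$$\big\|r_k^{-1}D_{y_k}f\big\|_q\le\sum_{j=k}^N2^{-(j-k)/2}\big\|r_j^{-1}Q_jf\big\|_q.$$
The proposition follows from \eqref{eq:Qk} and Young's convolution inequality.
\end{proof}

\section{Embeddings into other Banach spaces}\label{sec:other}

Lemma~\ref{lem:upper-p} exploits the failure of type $2$, and Lemma~\ref{lem:upper-q} exploits the failure of cotype $2$. In this section we show that any failure of either property is enough, provided that the layers are numerous and their scales are far apart.

Let $m,b\ge1$ be integers and let $1\le A<\infty$. Set $N=mb$ and $\Lambda=\{b,2b,\dots,mb\}$. Let $A_k=A$ for $k\in\Lambda$ and $A_k=\infty$ for all other $k\ge1$. We denote the resulting space $M_N$ by $M(m,A,b)$. By \eqref{eq:main-q},
\begin{equation}\label{eq:sparse-lower}
c_2(M(m,A,b))\gtrsim\sqrt m/A.
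\end{equation}
The maps below take values in $\ell_2$--sums of copies of $L_2$ and $L_2(X)$. Such a sum is isometric to a subspace of some $L_2(\mu;X)$, so the maps yield embeddings into $\ell_2(X)$. The implicit constants in the next two lemmas are absolute.

\begin{lemma}\label{lem:no-type}
Suppose that $X$ does not have type $2$. For every $m$ there is a $b_0$ such that $c_{\ell_2(X)}(M(m,A,b))\lesssim1$ for all $b\ge b_0$ and $A\ge1$.
\end{lemma}

\begin{proof}
Let $K_n$ be the least constant such that $\E\|\sum_{i\le n}\varepsilon_ix_i\|^2\le K_n\sum_{i\le n}\|x_i\|^2$ for all $x_1,\dots,x_n\in X$. Choose $n$ with $K_n\ge m$, and choose vectors with
$$\E\Big\|\sum\varepsilon_ix_i\Big\|^2=1,\qquad\sum\|x_i\|^2\le\frac2{K_n}.$$
For $t\in[0,1]$, let $\delta_1,\dots,\delta_n$ be independent $\{0,1\}$--valued variables of mean $t$, independent of the signs, and define
$$\Theta(t)=\E\Big\|\sum\varepsilon_i\delta_ix_i\Big\|^2.$$
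Jensen's inequality, the contraction principle, and the definition of $K_n$ give
\begin{equation}\label{eq:theta1}
t^2\le\Theta(t)\le\min\{1,2t\}.
\end{equation}
At least two of the $\delta_i$ are nonzero with probability at most $n^2t^2$. Hence
\begin{equation}\label{eq:theta2}
\Theta(t)\le t\sum\|x_i\|^2+n^2t^2\le\frac{3t}m\qquad\text{for }t\le\tau:=\frac1{mn^2}.
\end{equation}
Let $b\ge b_0:=\log_2(1/\tau)$.

Let $u_k^1,\dots,u_k^n$ be independent copies of the process $u_k$, independent of the signs, and let $U_k(x)=\sum_i\varepsilon_iu_k^i(x)x_i\in L_2(X)$. The variables $|\Delta u_k^i|$ are independent and $\{0,1\}$--valued with mean $h_k$, so $\|\Delta U_k\|^2=\Theta(h_k)$. The map $F=G_0\oplus\bigoplus_{k\in\Lambda}A^{-1}r_kU_k$ therefore satisfies
$$\|\Delta F\|^2=h_0+A^{-2}\sum_{k\in\Lambda}r_k^2\,\Theta(h_k).$$
For $k\in S$ we have $\Theta(h_k)\ge h_k/2$ by \eqref{eq:theta1}. Proposition~\ref{prop:dichotomy} then gives $\|\Delta F\|^2\ge\|z\|_\bA^2/2$.

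By \eqref{eq:saturated}, the layers in $S$ contribute at most $25\|z\|_\bA^2$ to $\|\Delta F\|^2$. The other layers in $\Lambda$ satisfy $h_k\le2^kh_0$, and we split them into three groups.
\begin{itemize}
\item If $2^kh_0\le\tau$, then $r_k^2\Theta(h_k)\le3h_0/m$ by \eqref{eq:theta2}. There are at most $m$ such layers.
\item If $\tau<2^kh_0\le1$, then $r_k^2\Theta(h_k)\le2h_0$ by \eqref{eq:theta1}. There is at most one such layer, because $b\ge b_0$.
\item If $2^kh_0>1$, then $r_k^2\Theta(h_k)\le2^{-k}$. These terms add up to at most $2h_0$.
\end{itemize}
Altogether, $\|\Delta F\|^2\le8h_0+25\|z\|_\bA^2\le33\|z\|_\bA^2$.
\end{proof}

\begin{lemma}\label{lem:no-cotype}
Suppose that $X$ does not have Gaussian cotype $2$. For every $D\ge1$ there is an $m_0\ge D^2$ such that $c_{\ell_2(X)}(M(m,\sqrt m/D,b))\lesssim1$ for all $m\ge m_0$ and $b\ge1$.
\end{lemma}

\begin{proof}
Let $A=\sqrt m/D$. We first find unit vectors $(x_k)_{k\in\Lambda}$ in $X$ with
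\begin{equation}\label{eq:unit}
\E\Big\|\sum_{k\in\Lambda}\gamma_kx_k\Big\|^2\le A^2.
\end{equation}
By hypothesis, there are finitely many nonzero $v_i\in X$ with
$$\sum\|v_i\|^2=1,\qquad\E\Big\|\sum\gamma_iv_i\Big\|^2\le\frac1{2D^2}.$$
Let $n_i=\lceil m\|v_i\|^2\rceil$. When $m$ is large, $n_i\le2m\|v_i\|^2$ for all $i$. Take $n_i$ copies of $v_i/\|v_i\|$ for each $i$. The Gaussian sum of these vectors has the law of $\sum_i\gamma_i\sqrt{n_i}\,v_i/\|v_i\|$, so its second moment is at most $m/D^2$ by the contraction principle. There are at least $m$ vectors. By the same principle, any $m$ of them satisfy \eqref{eq:unit}.

Now let $F(x)=G_0(x)\oplus\sum_{k\in\Lambda}A^{-1}r_kG_k(x)x_k$. Since the $G_k$ are independent,
$$\|\Delta F\|^2=h_0+\E\Big\|\sum_{k\in\Lambda}A^{-1}r_kh_k^{1/2}\gamma_kx_k\Big\|^2.$$
By the contraction principle, the expectation is at least $A^{-2}r_k^2h_k$ for each $k\in\Lambda$. Thus $\|\Delta F\|\ge\|z\|_\bA$.

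For the upper bound, we split the sum in two. The part over $\Lambda\cap S$ has norm at most $5\|z\|_\bA$ in $L_2(X)$, by \eqref{eq:saturated} and the triangle inequality. In the part over $\Lambda\setminus S$, every coefficient is at most $A^{-1}h_0^{1/2}$ by \eqref{eq:dominated}. That part has norm at most $h_0^{1/2}$, by the contraction principle and \eqref{eq:unit}. Hence $\|\Delta F\|\le7\|z\|_\bA$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

Given an admissible $\bA$, let $M(\bA)$ be the compact space that Lemma~\ref{lem:glue} produces from $M_1(\bA),M_2(\bA),\dots$. Call $p\in[1,\infty)$ \emph{good} if $p<2$ or $\sum_kA_k^{-p}<\infty$. By Proposition~\ref{prop:main}, $\sup_Nc_p(M_N)$ is finite exactly when $p$ is good.

If $p$ is not good, $M(\bA)$ does not embed into $L_p$. If $p$ is good, the $M_N$ embed with bounded distortion into finite-dimensional $\ell_p$ spaces, so $M(\bA)$ embeds into $\R\oplus\ell_p\cong\ell_p$.

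\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $A_k=\sqrt{k+1}$. Every $p\ne2$ is good and $2$ is not, which proves the first assertion.

Let $X$ be as in the second assertion. Then $X$ is infinite-dimensional, and $X\cong\R\oplus X_0$ for a closed hyperplane $X_0$ with the same types and cotypes as $X$. By Theorem~\ref{thm:MP}, there is a $p\in[1,\infty)\setminus\{2\}$ such that $X_0$ contains a $2$--isomorphic copy of every $\ell_p^n$. Hence $\sup_Nc_{X_0}(M_N)<\infty$, and $M(\bA)$ embeds into $X$ by Lemma~\ref{lem:glue}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
For $A_k=(k+1)^{1/q}$, the set of good exponents is $[1,2)\cup(q,\infty)$. For $A_k=\big((k+1)\log^2(k+e)\big)^{1/q}$, it is $[1,2)\cup[q,\infty)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:factor}]
Let $M$ be the space of Theorem~\ref{thm:range} for $I=[1,2)\cup[q,\infty)$. Identify $M$ with a bi-Lipschitz copy in $\ell_q$. By Theorem~\ref{thm:ext}, a bi-Lipschitz embedding $M\to\ell_p$ extends to a Lipschitz map $f\from\ell_q\to\ell_p$. If $f=h\circ g$ as in the statement, then $g|_M$ is a bi-Lipschitz embedding into $L_r$. This is impossible, because $r\notin I$.
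\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By Theorem~\ref{thm:Kw}, each $X_i$ fails to have type $2$ or fails to have Gaussian cotype $2$. Fix $j\ge1$. Choose $m\ge j^2$ so large that Lemma~\ref{lem:no-cotype} applies with $D=j$ to each of $X_1,\dots,X_j$ that lacks Gaussian cotype $2$. Then choose $b$ so large that Lemma~\ref{lem:no-type} applies to the others. The space $Y_j=M(m,\sqrt m/j,b)$ satisfies $c_{\ell_2(X_i)}(Y_j)\lesssim1$ for all $i\le j$, while $c_2(Y_j)\gtrsim j$ by \eqref{eq:sparse-lower}.

Every finite metric space embeds into $\ell_2(X_i)$ with finite distortion, so $\sup_jc_{\ell_2(X_i)}(Y_j)$ is finite for each $i$. Also, $\R\oplus\ell_2(X_i)$ is isomorphic to a subspace of $\ell_2(X_i)$. The compact space that Lemma~\ref{lem:glue} produces from the $Y_j$ therefore embeds into every $\ell_2(X_i)$, and it does not embed into Hilbert space.
\end{proof}

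\end{document}
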